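# Random meromorphic functions, fixed genus Hurwitz maps and Brownian surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a genus $g\ge0$ and sample $2n-2+2g$ independent uniform points on the round sphere. Choose uniformly a Riemann surface of genus $g$ carrying a meromorphic function of degree $n$ with these critical values. We prove that this surface, with the pull-back of the round metric rescaled by a constant times $n^{-1/4}$, converges in distribution to the Brownian surface of genus $g$. The associated Hurwitz map converges jointly to the same surface. This confirms, in every genus, a conjecture recorded by Chapuy, Louf and Walsh. The scaling constants do not depend on the genus.

## 1. Introduction and main results

### 1.1. Random branched covers and Brownian surfaces

Let $\mathbb S^2$ be the Riemann sphere with its round metric of radius one, and let $X$ be a compact connected Riemann surface of genus $g$. A meromorphic function $f:X\to\mathbb S^2$ of degree $n$ is *simple* if it has
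$$\ell=2n-2+2g$$
distinct critical values. Hurwitz [13] showed that the pairs $(X,f)$ with given critical values correspond, up to conjugation, to the factorisations
$$\tau_1\tau_2\cdots\tau_\ell=\mathrm{id}\tag{1.1}$$
into transpositions acting transitively on $[n]=\{1,\dots,n\}$.

The pull-back of the round metric turns $X$ into a surface of area $4\pi n$, with curvature one away from $\ell$ cone points of angle $4\pi$. Zvonkine [22] proposed branched covers as a model of two-dimensional gravity, on the evidence of their asymptotic enumeration. The usual discrete model is a uniform bipartite quadrangulation of genus $g$ with $n$ faces. With distances multiplied by $(9/8n)^{1/4}$, it converges to a random compact metric measure space $\mathbf S_g$, the *Brownian surface* of genus $g$. This is due to Le Gall [18] and Miermont [21] for $g=0$, and to Bettinelli and Miermont [3] for $g\ge1$. We show that random branched covers have the same limit.

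**Definition 1.1 (Main object).** Let $\nu$ be a probability measure on $\mathbb S^2$ which is invariant under rotations about the polar axis and has no mass at the poles. Sample $\ell$ independent points from $\nu$. Let $(X_n,f_n)$ be uniform among the simple covers of genus $g$ and degree $n\ge3$ with these critical values. We write $d_X$ for the distance on $X_n$ induced by the pull-back metric.

The main example is the normalised area measure. Another is the uniform measure on the equator.

**Theorem 1.2 (Main result).** *There is a constant $c_\nu\in(0,\infty)$ such that, for every fixed $g\ge0$,*
$$\Big(X_n,\ \frac{\sqrt3}{c_\nu\,n^{1/4}}\,d_X,\ \frac{\mathrm{area}}{4\pi n}\Big)\longrightarrow \mathbf S_g$$
*in distribution for the Gromov–Hausdorff–Prokhorov (GHP) topology.*

### 1.2. Hurwitz maps and the comparison of distances

The factorisation (1.1) is encoded by a connected *pure Hurwitz map* $M_n$ of genus $g$. Its vertex set is $[n]$, and it has an edge $\{i,j\}$ for each factor $(i\,j)$. Let $d_M$ be its graph distance. We also use an *oriented distance*: $\delta(i,j)$ is the least $k$ such that some subword of $(\tau_1\cdots\tau_\ell)^k$, read from left to right, sends $i$ to $j$. We identify $[n]$ with the fibre of $f_n$ over the south pole, so that $d_X$ is defined on $[n]$ too.

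**Theorem 1.3.** *Fix $g\ge0$.*

(i) *We have $\max_{i,j}|\delta(i,j)-\delta(j,i)|=o_p(n^{1/4})$. With the uniform measure and the symmetrisation of $\sqrt3\,n^{-1/4}\delta$, the set $[n]$ converges in distribution to $\mathbf S_g$.*

(ii) *There is a constant $c_M\in(0,\infty)$, independent of $g$, such that*
$$\max_{i,j}|d_M(i,j)-c_M\delta(i,j)|=o_p(n^{1/4}),\qquad \max_{i,j}|d_X(i,j)-c_\nu\delta(i,j)|=o_p(n^{1/4}).$$

**Corollary 1.4.** *For every fixed $g$, the uniform connected pure Hurwitz map of genus $g$ with $n$ vertices, with graph distances multiplied by $\sqrt3/(c_Mn^{1/4})$, converges in distribution to $\mathbf S_g$.*

Duchi, Poulalhon and Schaeffer gave bijections for branched covers [10, 11] and raised the question of convergence in the planar case. Chapuy, Louf and Walsh [7, Section 1.2] record convergence to Brownian surfaces, in the planar and fixed genus cases, as the conjectural part of the universality picture for Hurwitz maps. The closest result that we know for a model of Riemann surfaces is that of Budd and Curien [5], on hyperbolic spheres with many cusps.

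We start from the mobiles of [11], which adapt those of Bouttier, Di Francesco and Guitter [4]. They record only the oriented distances from one vertex. To compare these with other distances we use layers and subadditivity, an idea of Curien and Le Gall [9] which Carrance [6] applied to an oriented distance. We identify the limit by Le Gall's re-rooting argument [18].

The layers in [6, 9] are planar and exactly solvable. Ours have continuous boundary conditions, and we show that they forget them. Positive genus is reached by transplanting neighbourhoods of typical points into planar covers. Finally, ramification points can be arbitrarily close for $d_X$, so this metric is not deterministically comparable to $d_M$. We control it with the braid group action and the ELSV formula.

### 1.3. Open questions and perspectives

The constants $c_\nu$ and $c_M$ come from subadditivity, and we do not know their values. Our results say nothing about the complex structure of $X_n$, whose law one expects to be described in the limit by Liouville quantum gravity. They also do not cover the growing genus regime studied in [7].

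### 1.4. Plan of the paper

Section 2 describes the encoding and its scaling limit. Section 3 constructs a time constant for a class of local distances. Section 4 compares these distances in the planar case, and Section 5 does so in every genus. Section 6 treats the pull-back metric and completes the proofs.

## 2. Hurwitz mobiles and Brownian surfaces

Throughout, $R=n^{1/4}/\sqrt3$. Constants $C$ may change from line to line. An event depending on a large parameter $r$ holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(r^{-q})$ for every $q$.

### 2.1. Preliminary definitions

We measure longitudes in $\mathbb R/\mathbb Z$ and call them *times*. Cut the sphere along the meridian from each critical value to the north pole. The monodromies across these slits, ordered by time, form the uniform factorisation (1.1). Thus every edge $e$ of $M_n$ carries a critical value, with time $t_e$. The latitudes are i.i.d. and independent of everything else.

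The surface $X_n$ consists of $n$ round spheres, called *sheets*. Sheet $i$ is slit once for each edge at $i$, and the two slits of an edge are glued crosswise. Every point is within distance $\pi$ of the south pole of its sheet.

Attach to each vertex a copy of $\mathbb R/\mathbb Z$, its *circle*. A *forward path* moves along circles at unit speed and may cross an edge $e$ at time $t_e$. For a walk $\omega$ in $M_n$ we use three quantities:

- $|\omega|$ is the number of its distinct vertices minus one.
- $\mathrm{dur}(\omega)$ is the sum of the fractional parts of $t_{e'}-t_e$ over consecutive edges $e,e'$.
- $\mathrm{len}(\omega)$ is the infimum of the lengths of curves which join the south poles of its end sheets and cross slits as prescribed by $\omega$.

From now on we define $\delta(i,j)$, for $i\ne j$, as the minimum of $1+\mathrm{dur}(\omega)$ over walks from $i$ to $j$. This changes $\delta$ by at most one and makes it rotation invariant. It satisfies the triangle inequality, and $\delta\le d_M$.

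A *cost* is one of the following functions of a nontrivial walk, where $\theta>0$ is fixed:
$$L^M=|\omega|,\qquad \vec L_\theta=1+\mathrm{dur}(\omega)+\theta|\omega|,\qquad L^X_\theta=\mathrm{len}(\omega)+\theta|\omega|.$$
Trivial walks have cost zero. Each cost $L$ has the following properties, for some constant $K$.

- **(C1)** It depends only on the walk and on the critical values of the edges incident to its vertices, up to a common rotation about the axis.
- **(C2)** It is subadditive under concatenation, a single edge costs at most $K$, and $L(\omega)\ge|\omega|/K$.
- **(C3)** If $\omega_1,\dots,\omega_q$ are vertex-disjoint subwalks of $\omega$, then $\sum L(\omega_a)\le L(\omega)+Kq$.

We write $d(i,j)$ for the infimum of the costs of walks from $i$ to $j$. It is symmetric for $L^M$ and $L^X_\theta$.

### 2.2. Mobiles

Consider a loopless multigraph on $[n]$ whose vertices and edges have real *heights*, distinct modulo one, with $h_i<h_e<h_i+1$ whenever $i\in e$. Identify the circle of $i$ with $[h_i,h_i+1)$. The *contour* climbs at unit speed, crosses every edge that it meets, and *falls* from $h_i+1$ to $h_i$ at the top of a circle.

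The graph is a *mobile* if the contour has a single orbit, necessarily of period $n$. It has *genus* $g$ if it has $n-1+2g$ edges. Mobiles are considered up to a common shift of heights. Let $v(t)$ and $Y(t)$ be the vertex and the right-continuous height of the contour at time $t$. Let $o$ be the lowest vertex.

For $k\ne o$, let $I_k$ be the contour interval which ends with the fall at $k$ and begins at the last earlier time with height at most $h_k$. Let $\pi(k)$ be the vertex visited at its beginning. The *entry edge* $e_k$ joins $\pi(k)$ to $k$ and has height $h_k$.

The following is a continuous-time form of the bijection of [11].

**Proposition 2.1.** *Add all entry edges, reduce heights modulo one, and mark the bottom of the circle $o$. Up to null sets, this is a volume-preserving bijection from mobiles of genus $g$ to connected pure Hurwitz maps of genus $g$ with edge times and a marked point on a circle, considered up to rotation. Moreover,*
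$$|h_i-h_o-\delta(o,i)|\le1.\tag{2.1}$$

*Proof.* A *particle* is a forward path which crosses every edge that it meets. The product of the transpositions is the identity exactly when all particle orbits have length one.

Start from a mobile. The intervals $I_k$ are nested or disjoint. Let $I_o$ be a full period, starting at the fall at $o$. Removing from $I_k$ all smaller intervals $I_j$ leaves a closed particle orbit, along which the height climbs continuously from $h_k$ to $h_k+1$. These $n$ orbits cover all circles, so the product is the identity. Heights increase at speed at most one along forward paths, with equality along the path from the marked point that uses entry edges. So the height of a point is $h_o$ plus the least duration of a forward path to it from the marked point. This gives (2.1) and injectivity.

Conversely, start from a marked map and define heights by least durations. Each circle $i$ is mapped onto an interval $[h_i,h_i+1)$. For $i\ne o$, it is first reached through an edge $e_i$ from a lower circle $\pi(i)$. Delete these edges.

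A particle orbit has length one, so it reaches the top of exactly one circle $k$. Call it $B_k$. It starts on $\pi(k)$ at height $h_k$, or at the marked point if $k=o$. We claim that the contour started there covers $B_k$ and stays above $h_k$ until it falls at $k$. Indeed, it follows $B_k$ except when $B_k$ takes an edge $e_j$ from $\pi(j)$ to $j$, where $h_j>h_k$. By downward induction on heights, it then makes a detour above $h_j$ and rejoins $B_k$ at the bottom of $j$.

Every $B_j$ with $j\ne o$ is covered by such a detour from a lower orbit. Hence the contour has one orbit, and the deleted edges are its entry edges. The correspondence is locally a translation, so it preserves volume. ∎

Let $U_n$ be the uniform mobile of genus $g$. It encodes $M_n$ with a uniform marked point. In genus zero it is a uniform labelled tree whose offsets $h_e-h_i$ are independent and uniform on $[0,1]$. The total volume is then $n^{n-2}$. Let $N_{g,n}$ count the factorisations (1.1). Appending $2g$ equal factors to a planar one gives
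$$N_{g,n}\ge N_{0,n}=(2n-2)!\,n^{n-3}.\tag{2.2}$$

For $\min Y\le y\le Y(t)$, let $\gamma_t(y)$ be the vertex visited at the last time $s\le t$ with $Y(s)\le y$. As $y$ increases, this time advances at unit speed and jumps over intervals $I_k$. Hence $\gamma_t$, read upwards, is a forward path. We call it the *geodesic from $t$*. Two geodesics agree below the minimum of $Y$ between their starting times.

A *free tree planted at height $a$* has a root half-edge of height $a$ and a root vertex of height $a-V$, with $V$ uniform on $[0,1]$. Child edges are placed on its circle by a Poisson process of rate one, and each carries an independent free tree. Edges and vertices receive independent latitudes, the latter for their entry edges.

Conditioned on having $n$ vertices, a free tree is the planar $U_n$ rooted at a uniform contour time. Along a branch, edge heights make steps $\xi=V'-V$ of variance $1/6$. The probability that $p$ free trees have $m$ vertices in total is
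$$P_p(m)=\frac pm\,\frac{e^{-m}m^{m-p}}{(m-p)!}\le \frac{Cp}{m^{3/2}}e^{-p(p-1)/2m}\le \frac{C'}{p^2}.\tag{2.3}$$
For $p=O(\sqrt m)$ it is equivalent to $p\,(2\pi m^3)^{-1/2}e^{-p^2/2m}$. This gives the following absolute continuity property.

**(AC)** *If $p\asymp\sqrt m$ free trees are conditioned to have total size $m$, then any fixed $(1-\beta)p$ of them have density at most $C\beta^{-2}$ with respect to independent free trees.*

### 2.3. Key elements from the classical case

In genus zero, the *continuum mobile* is the tree coded by a normalised Brownian excursion, labelled by Brownian motion indexed by this tree.

For $g\ge1$, a *scheme* is a rooted one-face map of genus $g$ whose vertices, called nodes, have degree at least three. Choose a cubic scheme, edge lengths $\sigma_e$ and node labels $z_v$, with label zero at the root, with density proportional to
$$\Sigma e^{-\Sigma^2/2}\prod_e\sigma_e^{-1/2}e^{-(z_{e^+}-z_{e^-})^2/2\sigma_e},\qquad \Sigma=2\sum_e\sigma_e.\tag{2.4}$$
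Interpolate the labels by Brownian bridges. This labelled metric graph is the *core*. Along the boundary of its face, graft the forest coded by a Brownian motion conditioned to hit $-\Sigma$ for the first time at time one. Extend the labels as Brownian motion indexed by the trees.

In both cases the contour is indexed by $[0,1]$, viewed as a circle. Write $Z_t$ for the label at time $t$, and $s\sim t$ if the same point is visited at $s$ and $t$. Put
$$D^\circ(s,t)=Z_s+Z_t-2\max\big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\big).$$
Let $D$ be the largest pseudo-metric which is at most $D^\circ$ and vanishes on $\sim$. We use the following known results.

**Theorem 2.2.**

(i) [1, 3, 18, 21] *The quotient of $([0,1],D,\mathrm{Leb})$ by $\{D=0\}$ is $\mathbf S_g$. The distance from $t$ to the point of minimal label is $Z_t-\min Z$. For independent uniform times $S,T$, the variables $D(S,T)$ and $Z_T-\min Z$ have the same law.*

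(ii) [2, Theorems 1 and 3] *The space $\mathbf S_g$ is homeomorphic to the closed orientable surface of genus $g$. For $g\ge1$, every point of the core is joined to the point of minimal label by two geodesics which form a non-contractible loop.*

(iii) [17, Lemma 6.1] *For $g=0$ and $\varepsilon\le1$, we have $\mathbb E\big[\mathrm{Leb}\{Z\le\min Z+\varepsilon\}^2\big]\le C\varepsilon^7$.*

Let $\mathrm{sys}$ denote the infimum of the lengths of non-contractible loops. Small loops in a compact surface are contractible, so (ii) gives
$$\rho:=\min_{\rm core}Z-\min Z\ge\tfrac12\,\mathrm{sys}(\mathbf S_g)>0.\tag{2.5}$$

### 2.4. The scaling limit of mobiles

For $g\ge1$, the *core* of $U_n$ is obtained by repeatedly removing leaves. Contracting its chains of degree two vertices gives a scheme, which we root uniformly. The contour starts at this root, whose height is set to zero. A *core time* is a time at which the contour visits the core.

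**Proposition 2.3.** *The $U_n$ can be coupled with the continuum mobile so that, almost surely:*

(i) *$Y(n\,\cdot)/R\to Z$ uniformly;*

(ii) *if $s\sim t$, then $s$ and $t$ are limits of rescaled visits to a common vertex;*

(iii) *for $g\ge1$, the rescaled sets of core times converge in the Hausdorff sense.*

*Proof.* Consider a child edge at forward distance $a\in(0,1)$ from the parent edge on a circle. Its height displacement is $a-1$ with probability $a$, and $a$ otherwise. So, given the number of children, each displacement is bounded and centred. The invariance principles of [14, 20] therefore apply to free trees, both conditioned on their size and in i.i.d. sequences. Tree distances are rescaled by $2\sqrt n$ and heights by $(2\sqrt n/6)^{1/2}=R$. The contour makes $2t+O_p(\sqrt n)$ edge crossings by time $t$, uniformly in $t$. This proves the case $g=0$.

For $g\ge1$ we follow the scheme decomposition of [1, 8]. There are $kn^{n-k-1}$ forests on $[n]$ with $k$ given roots. So the law of the core is proportional to Lebesgue measure on its heights times $P_k(n)$, where $k$ is its number of vertices.

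Fix a scheme with $E$ edges, and let the chain $e$ have $k_e$ internal vertices. Integrating over the heights in this chain gives at most the density of a sum of $k_e+1$ steps $\xi$, evaluated at the height difference of its nodes. This density is at most $C(k_e+1)^{-1/2}$. Integrate the node heights along a spanning tree $\mathsf t$ of the scheme. By (2.3), its total weight is at most
$$\frac Cn\sum_{(k_e)}e^{-\sum k_e/\sqrt n}\prod_{e\notin\mathsf t}(k_e+1)^{-1/2}=O\big(n^{-1+(E-g)/2}\big).$$
For a cubic scheme, which has the largest $E$, the cyclic order at each node contributes asymptotically a factor $1/2$. The local limit theorem and dominated convergence now show that only cubic schemes survive. They also show that the variables $k_e/2\sqrt n$ and $h_v/R$ have the limiting density (2.4).

Given these data, the edge heights along a chain form a random walk bridge, which converges to a Brownian bridge [19]. An internal circle contributes lengths $\{\xi\}$ and $1-\{\xi\}$ to the two sides of its chain. Each half of the bridge has bounded density with respect to a free walk. Hence both sides are asymptotically traversed at speed $1/2$ per vertex.

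Given the core, the number $N$ of grafted trees is $1+\mathrm{Bin}(n-k-1,k/n)$, so $N/k\to1$. They are grafted at independent uniform points of the core contour, and are free trees conditioned on total size $n-k$. The density of the first $(1-\beta)N$ of them with respect to free trees converges, by the asymptotics of $P_p(m)$, to the corresponding Brownian density. The last $\beta N$ are negligible as $\beta\to0$, by (AC). So the labelled forest and its coding walk converge to those of Section 2.3. Skorokhod's representation theorem gives (i)–(iii). ∎

## 3. Proofs: the time constant

We fix a cost $L$. All estimates in this section are uniform in the root heights.

### 3.1. Notation

A *forest* is a finite, cyclic or bi-infinite sequence of planted trees. Its contour is the concatenation of their contours, and the times between trees are *junctions*. It is *at level $y$* if its root heights lie in $[y-1,y]$. It is *free* if its trees are independent free trees with given root heights. Geodesics and entry edges are defined as before. We omit $e_k$ if $I_k$ does not exist or begins at a junction. A rooted planar mobile is a cyclic forest with one tree.

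Let $W(i)$ be the least height of an edge between $i$ and the root of its tree, the root half-edge included. Note that $W(i)<h_i+1$. In a forest at level $y$, a vertex $i$ is *interior* if $W(i)<y-2$. In a finite non-cyclic forest we also require the contour to go below $h_i$ before the first visit and after the last visit to $i$. A *walk in the forest* is a walk through interior vertices.

If the root heights of $F$ are at least $y-1$, the vertices with $W<y$ form a forest $F_y$ at level $y$. Outside $F_y$ the contour stays above $y-1$. So every time outside $F_y$ determines a junction of $F_y$, which has the same geodesic below $y-1$.

Suppose that $F$ is free. Conditionally on the part of $F$ outside $F_y$, including the root heights of $F_y$, the forest $F_y$ is free. Each tree of $F$ contributes on average one tree to $F_y$, because the walk with steps $\xi$ is recurrent.

**Lemma 3.1 (Locality).**

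(i) *If the ends of an edge $e$ have different values of $W$, both values lie in $[h_e,h_e+1)$.*

(ii) *Let $F'$ be $F_y$, or a finite sequence of consecutive trees of $F_y$. Every interior vertex of $F'$ has the same incident edges in $F'$ as in $F$.*

*Proof.* Part (i) is clear for tree edges. During $I_k$ the contour stays above $h_k$. It crosses every edge on the path from $\pi(k)$ to $k$, which passes through both roots if the two trees differ. The smaller value of $W$ is attained on this path, which gives (i).

For (ii), let $e_k$ be incident to an interior vertex $i$, in either forest. If $I_k$ leaves the tree of $F'$ containing $i$, the same observation gives $h_k\le W(i)<y-2$. So the parts of the contour above $y-1$ play no role. Finally, $I_k$ cannot extend past a time of height less than $h_i$. ∎

In particular, by (C1), a walk in $F'$ has the same cost in $F$.

### 3.2. Deep trees forget their root

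For a free tree planted at height $x>0$, consider the ordered list of root heights of its forest at level $0$. Let $\mu_x$ be the law of this list, restricted to nonempty lists. Its mass $\phi(x)$ is the probability that some edge has negative height. The first estimate is of a classical type, see [16].

**Lemma 3.2.** *We have $\phi(x)\asymp x^{-2}$ as $x\to\infty$.*

*Proof.* The lower bound follows from (2.3) and Proposition 2.3, applied to sizes of order $x^4$.

Set $\phi=1$ on $[-1,0)$. Then $\phi$ is the minimal solution of
$$\phi(x)=\mathbb E\Big[1-\exp\Big(-\int_0^1\phi(x-V+t)\,dt\Big)\Big],\qquad x\ge0.$$
Let $w(x)=A^2/(x+A)^2$. Since $1-e^{-z}\le z-z^2/6$ on $[0,2]$, the right-hand side evaluated at $w$ is at most $w(x)+(CA^2-A^4/C)(x+A)^{-4}$. So $w$ is a supersolution for large $A$, and $\phi\le w$. ∎

**Lemma 3.3.** *If $x\to\infty$ and $x'-x=o(x)$, then $\|\mu_x-\mu_{x'}\|=o(x^{-2})$ in total variation.*

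*Proof.* Let $N$ be the number of children of the root whose lists are nonempty. When $N=1$, the list of the tree is the list of that child. Hence
$$\|\mu_x-\mathbb E\mu_{x+\xi}\|\le2\,\mathbb E[N(N-1)]\le Cx^{-4}.$$
Choose $k$ with $1+|x-x'|^2\ll k\ll x^2$. Run the random walk from $x$ for $k$ steps, stopping it if it goes below $x/2$, and let $S$ be its final position. Iteration gives $\|\mu_x-\mathbb E\mu_S\|\le Ckx^{-4}$. The same holds from $x'$.

The two laws of $S$ are at total variation distance $o(1)$, by Kolmogorov's inequality and the local limit theorem. Since $\|\mu_S\|\le Cx^{-2}$, the lemma follows. ∎

### 3.3. First bound on geodesics

Let $G_t(y,y')$ be the number of distinct vertices of $\gamma_t$ between the levels $y\ge y'$. By loop erasure, any two of them are joined, in either direction, at cost at most $KG_t(y,y')$.

**Lemma 3.4.** *There is $\kappa>0$ such that, for a junction $t$ of a free forest at level $0$ and $y'\le y\le0$,*
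$$\mathbb E\,e^{\kappa G_t(y,y')}\le C^{1+y-y'}.$$

*Proof.* Explore the contour backwards from $t$, and let $\tau_k$ be the first time that the height is at most $-k$. Let $N_k$ count the vertices first entered during $[\tau_k,\tau_{k+1})$ at a height at most $-k+1$.

The tree beyond a newly entered edge is free and independent of the past. With a fixed probability $q_0>0$, the exploration then descends by more than $1/2$ and enters a new vertex, four times in a row. If this happens at a counted vertex, it passes below $-k-1$. So $\mathbb P(N_k>4j)\le(1-q_0)^j$, conditionally on the past at $\tau_k$.

The vertex $\gamma_t(z)$ was entered at a height within one of $z$, no later than the first passage at $z$. It is therefore counted by some $N_k$ with $-z-2<k\le-z$. Summing over the relevant $k$ proves the lemma. ∎

Let $\gamma$ be the geodesic from a distinguished junction of a bi-infinite free forest at level $0$. For an integer $r\ge1$, let $T(r)$ be the infimum of the costs of walks in the forest from $\gamma(-5)$ to $\gamma(-5-r)$. Let $\bar T(r)$ be the supremum of $\mathbb ET(r)$ over all root heights.

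Conditioning on the part outside $F_{-r}$ gives $\bar T(r+r')\le\bar T(r)+\bar T(r')$. We define the *time constant*
$$c=\lim_{r\to\infty}\frac{\bar T(r)}r=\inf_r\frac{\bar T(r)}r.\tag{3.1}$$
It is finite by Lemma 3.4. It is at least $1/K$, because adjacent vertices differ in height by less than one.

### 3.4. The upper bound

Let $J_t(y)$ be the closure of the largest interval around $t$ on which $Y>y$. An edge is *visible* in an interval $J$ if it is a mobile edge crossed during $J$, or an entry edge $e_k$ with $I_k\subset J$. The edges of $\gamma_t$ above level $y$ are visible in $J_t(y)$.

**Proposition 3.5.** *Fix $\varepsilon>0$ and a junction $t$ of a cyclic or bi-infinite free forest at level $0$. The following holds w.o.p., for all $-r^2\le y'\le y\le-5$ with $y-y'\le r$ and $y'>\inf Y$. There is a walk in the forest from $\gamma_t(y)$ to $\gamma_t(y')$ whose edges are visible in $J_t(y')$ and whose cost is at most $c(y-y')+\varepsilon r$.*

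*Proof.* Choose an integer $b$ with $\bar T(b)+1\le(c+\varepsilon)b$. We first localise $T(b)$.

By Lemma 3.4 and (C2), a walk of cost at most $T(b)+1$ has at most $m$ vertices, with probability close to one when $m$ is large. Call a tree *low* if it goes below $-b-m-10$. No step of such a walk passes over a low tree. So the walk lies in the window between the $(m+3)$rd low trees on either side of $t$, and its vertices are interior there. Each tree is low with probability bounded below. Hence, for $N$ and then $B$ large, the following has probability as close to one as we wish:

- the walk is a walk in the window formed by the $N$ trees on each side of $t$;
- no tree of this window has an edge below $-B$.

Now take any forest containing such a window. If no tree of the window has an edge below $-B$, and the window contains a walk from $\gamma_t(-5)$ to $\gamma_t(-5-b)$, let $\zeta$ be the smaller of the infimal cost of such walks and $KG_t(-5,-5-b)$. Otherwise let $\zeta=KG_t(-5,-5-b)$. By Lemma 3.4 and the Cauchy–Schwarz inequality, we can fix $N$ and $B$ so that $\mathbb E\zeta\le(c+2\varepsilon)b$.

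Let $\zeta_j$ be this variable for the forest at level $-jb$. Given the part outside that forest, $\zeta_j$ has mean at most $(c+2\varepsilon)b$ and a bounded exponential moment. It is determined by the part outside $F_{-(j+j_0)b}$, for a fixed $j_0$. We apply the exponential Markov inequality in each residue class modulo $j_0$. W.o.p., every sum of $q\le r$ consecutive $\zeta_j$ with $j\le r^2$ is then at most $(c+2\varepsilon)bq+\varepsilon r$.

In the cyclic case we set $\zeta_j=0$ when there are fewer than $2N$ trees at level $-jb$. At each such level the next forest is empty with probability at least $e^{-2N}$. So w.o.p. at most $\log^2r$ of these levels are nonempty.

On those blocks, on the incomplete end blocks and on the last $B+10$ units of height, we follow $\gamma_t$ itself. This costs $O(\log^4r)$ w.o.p. All other windows used lie in $J_t(y')$. Since $\varepsilon$ is arbitrary, the result follows. ∎

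**Corollary 3.6.** *Fix $\varepsilon>0$. In a uniform planar mobile with at most $r^{10}$ vertices, the following hold w.o.p., for all $t$ and $\min Y<y'\le y\le Y(t)$:*

(i) *$G_t(y,y')\le C(y-y'+\log^2r)$;*

(ii) *if $y-y'\le r$, there is a walk from $\gamma_t(y)$ to $\gamma_t(y')$, visible in $J_t(y')$, of cost at most $c(y-y')+\varepsilon r$.*

*Proof.* The rooted mobile is a free tree conditioned on an event of polynomial probability, and its law is invariant under shifts of the contour. So the bounds of Lemma 3.4 and Proposition 3.5 hold w.o.p. from all integer times at once. New vertices are met at rate one, so w.o.p. each unit interval visits $O(\log^2r)$ vertices.

For general $t$ we may assume $y=Y(t)$. The geodesic $\gamma_t$ then runs through vertices visited in $[\lfloor t\rfloor,t]$ until it merges with $\gamma_{\lfloor t\rfloor}$. The first five levels of the latter cost $O(\log^2r)$. ∎

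### 3.5. The lower bound

**Proposition 3.7.** *Fix $A,\eta>0$. Let $F$ be a finite non-cyclic free forest at level $0$ with at most $Ar^2$ trees. With probability tending to one, every walk in $F$ from $\{W\ge-10\}$ to $\{W\le-r+10\}$ costs at least $(c-\eta)r$.*

*Proof.* By Lemma 3.3 we can choose $s\to\infty$ with $s=o(r)$ and
$$r^2\sup_{a,a'\in[-1,0]}\|\mu_{s+a}-\mu_{s+a'}\|\to0.\tag{3.2}$$
Fix $\varepsilon>0$, small in terms of $\eta$. For a junction $j$, the two ends of $F$ included, let $E_j$ be the event that there is a walk in $F_{-s}$ from a vertex $x$ to a vertex $z$ such that:

- its cost is at most $(c-\eta/2)r$;
- $|h_x+2s|\le3$, and $h_z,W(z)\in[-r,-r+15]$;
- the contour between $j$ and some visit to $x$ stays above $-\varepsilon r-1$.

This event depends only on $F_{-s}$ and the position of $j$ in it.

*Step 1: $\mathbb P(E_j)\to0$, uniformly in $j$.* Fix a large integer $B$. By (3.1) there is a bi-infinite free forest $F^*$ for which $\mathbb ET(Br)\ge cBr-1$. Proposition 3.5 and Lemma 3.4 give $\mathbb E(T(Br)-cBr)^+=o(r)$. Hence, in $F^*$,
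$$T(Br)=cBr+o_p(r).\tag{3.3}$$
By (3.2), changing the root heights of $F$ changes $\mathbb P(E_j)$ by $o(1)$. So we may assume that $F$ is a window of $F^*$ and that $j$ is the distinguished junction.

A geodesic from a time in this window runs inside one tree and then follows the geodesic of a junction. With probability $1-o(1)$, all trees of the window have at most $r^{10}$ vertices, and all these geodesics satisfy Corollary 3.6(i) down to level $-r^2$. The window has $O_p(r^2)$ junctions at level $-r$, so Proposition 3.5 holds for all of them. Finally, with probability at least $1-CA/B^2$, no edge of the window is below $-Br$. All its geodesics then pass through $\gamma(-5-Br)$.

Suppose that these events and $E_j$ occur. Go down $\gamma$ from level $-5$ to level $-\varepsilon r-2$, then up to $x$ along its geodesic. This costs at most $C\varepsilon r$. Follow the given walk to $z$. Then descend from $z$ to level $-r-5$, at cost $O(\log^2r)$. Since $z\notin F^*_{-r}$, we are now on the geodesic of a junction of $F^*_{-r}$, and Proposition 3.5 completes the route. We obtain
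$$T(Br)\le C\varepsilon r+(c-\eta/2)r+c(B-1)r.$$
For small $\varepsilon$ this has probability $o(1)$, by (3.3). So $\limsup\mathbb P(E_j)\le CA/B^2$, and $B$ is arbitrary.

*Step 2: finitely many junctions suffice.* Call a tree *deep* if it has an edge below $-\varepsilon r$. Split $F$ into groups of at most $\beta r^2$ consecutive trees, using $O(A/\beta)$ groups. By Lemma 3.2, the probability that some group has two deep trees is $O(A\beta\varepsilon^{-4})$.

For one tree of $F$, let $N$ count the deep trees that it contributes to $F_{-3s}$. Then $\mathbb EN$ is an average of values $\phi(\varepsilon r-3s+O(1))$, while $\mathbb P(N\ge1)=\phi(\varepsilon r+O(1))$. Lemma 3.3 gives
$$\mathbb P(N\ge2)\le\mathbb EN-\mathbb P(N\ge1)=o(r^{-2}).$$
We may thus assume that each group contains at most one deep tree of $F_{-3s}$.

Consider a walk violating the proposition. Let $z$ be its first vertex with $W\le-r+10$. Let $x$ follow the last earlier vertex with $W\ge-2s$. By Lemma 3.1 and (C3), the subwalk from $x$ to $z$ is a walk in $F_{-s}$ with the first two properties above. Moreover $x\notin F_{-3s}$, so one end $j$ of its group is not separated from a visit to $x$ by the deep tree. Hence $E_j$ occurs. Apply Step 1 to these $O(A/\beta)$ junctions, and let $\beta\to0$. ∎

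## 4. Proofs: the planar case

In this section $g=0$. Define $D_n^\circ$ from $Y$ as $D^\circ$ was defined from $Z$. By Corollary 3.6(i), w.o.p.
$$d_M(v(s),v(t))\le C\big(D_n^\circ(s,t)+\log^2n\big)\qquad\text{for all }s,t.\tag{4.1}$$
The same bound follows for $d$ and $\delta$.

Root the mobile at a uniform contour time, at height zero. Let $r=\lfloor\varepsilon R\rfloor$ and $y=-uR$. A *crossing* is a walk inside $\{y-r\le W<y-2\}$ from $\{W\ge y-10\}$ to $\{W\le y-r+10\}$. For fixed $\eta>0$, let $\mathcal B_n(u,\varepsilon)$ be the event that some crossing costs less than $(c-\eta)r$.

The forest $F_y$ is cyclic, so we must exclude cheap crossings that wind around it. We do this by a volume argument.

**Lemma 4.1.** *For almost every $u>0$, $\ \lim_{\varepsilon\to0}\limsup_n\mathbb P(\mathcal B_n(u,\varepsilon))=0$.*

*Proof.* Assume that $-u$ is not an atom of $\min Z$. Let $F_y$ have $p$ trees and $m$ vertices. By Proposition 2.3, $\limsup_n\mathbb P(p\ge1,\ m<\kappa n)$ tends to zero with $\kappa$.

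A free tree has size $n$ with probability of order $n^{-3/2}$. For a free tree we also have $\mathbb Ep=1$ and $\mathbb P(p\ge1)=\phi(uR)$. So (2.3) gives, for the conditioned tree,
$$\mathbb P(p>\Lambda R^2)\le C\Lambda^{-3},\qquad \mathbb P(1\le p<R^2/\Lambda,\ m\ge\kappa n)\le C\Lambda^{-1}\kappa^{-3/2}u^{-2}.$$
We may therefore condition on the part outside $F_y$ and assume $m\ge\kappa n$ and $R^2/\Lambda\le p\le\Lambda R^2$. The constants below depend on $\kappa$ and $\Lambda$, but not on $\varepsilon$.

Divide the trees into four consecutive groups of nearly equal size. By (AC) and Proposition 3.7, with probability $1-o(1)$ no cheap crossing is a walk in the window formed by three groups.

Consider any other cheap crossing. For each of its vertices $i$, take the contour arc between the first and last visits to $i$, and extend it in both directions until the contour goes below $h_i$. The union of these arcs is connected and meets all four groups. So it covers one group entirely. Each junction inside this group lies in one of the extensions, and is therefore within $D_n^\circ$-distance $Cr$ of the crossing. The crossing has at most $Cr$ vertices. By (4.1), the roots of the trees in this group are within graph distance $Cr$ of each other.

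For a suitable $C_1$, a free tree has probability at least $r^{-2}/C$ of having at least $r^4$ vertices and all heights within $C_1r$ of its root. By (AC), with probability tending to one as $\varepsilon\to0$, every group has at least $\varepsilon^{-2}/C$ such trees. So $M_n$ contains a set of at least $\varepsilon^2n/C$ vertices whose graph diameter is at most $C\varepsilon R$.

The existence of such a set is a property of the unmarked map. Given that it exists, $o$ belongs to it with probability at least $\varepsilon^2/C$. In that case at least $\varepsilon^2n/C$ vertices have height at most $h_o+C\varepsilon R$. By Theorem 2.2(iii) and Markov's inequality, such a set exists with limiting probability at most $C\varepsilon^{-2}\varepsilon^{-4}\varepsilon^7=C\varepsilon$. ∎

**Proposition 4.2.** *For $g=0$ and every cost, $\max_{i,j}|d(i,j)-c\,\delta(j,i)|=o_p(R)$.*

*Proof.* Let $x$ be the root vertex. Corollary 3.6 gives $d(x,o)\le c|h_o|+o_p(R)$.

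By Lemma 3.1(i), a walk from $x$ to $o$ contains a crossing of every layer $[y-r,y]\subset[h_o,0]$. Crossings of successive layers are vertex-disjoint. Apply (C3) to a grid of layers and average over its shifts. For fixed $\varepsilon$ we obtain
$$\frac{d(x,o)}R\ge(c-\eta)\,\mathrm{Leb}\big\{u\in[0,|h_o|/R-\varepsilon]:\mathcal B_n(u,\varepsilon)\text{ fails}\big\}-o_p(1).$$
Lemma 4.1, dominated convergence and (2.1) now give $d(x,o)=c\,\delta(o,x)+o_p(R)$.

Given $M_n$, the pair $(x,o)$ is uniform. So the estimate holds for all but a vanishing fraction of pairs. By (4.1) and Proposition 2.3, both rescaled distances are asymptotically equicontinuous in the contour parametrisation. The estimate therefore holds for all pairs. ∎

**Corollary 4.3.** *The time constant of $\vec L_\theta$ is at most $1+C\theta$, with $C$ independent of $\theta$.*

*Proof.* A geodesic read upwards is a forward path. So Corollary 3.6(i) gives $d(o,x)\le(1+C\theta)\delta(o,x)+o_p(R)$. On the other hand, $d(o,x)$ has the same law as $d(x,o)=c\,\delta(o,x)+o_p(R)$. Since $\delta(o,x)/R$ converges in law to a positive finite variable, $c\le1+C\theta$. ∎

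## 5. Proofs: positive genus

### 5.1. The oriented distance

**Lemma 5.1.** *The bound (4.1) holds w.o.p. in every fixed genus.*

*Proof.* Delete $2g$ edges of $U_n$ to leave a spanning tree, which is a planar mobile. The mobiles having a spanning tree in a given set $\mathcal E$ have volume at most $n^{4g}\mathrm{vol}(\mathcal E)$. By (2.2), the total volume in genus $g$ is at least $n^{n-2}\ell^{-2g}$. So the spanning tree satisfies Corollary 3.6(i) w.o.p.

The contour of $U_n$ is a rearrangement of $4g$ intervals of the contour of this tree. Hence each of its geodesics is made of at most $4g+1$ pieces of geodesics of the tree. ∎

**Proposition 5.2.** *For every $g\ge0$, in the coupling of Proposition 2.3,*
$$\sup_{s,t}\big|\delta(v(ns),v(nt))/R-D(s,t)\big|\to0\qquad\text{in probability.}$$

*Proof.* By Lemma 5.1 we may pass to a subsequence along which the rescaled $\delta$ converges, jointly with the mobile, to a continuous function $\vec D$. We may assume that the convergence is almost sure. The function $\vec D$ satisfies the triangle inequality, vanishes on $\sim$, and is at most $CD^\circ$.

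We claim that $\vec D\le D^\circ$. Let $\sigma_t(u)$ be the last time before $t$ with label $u$. Geodesics are forward paths, so $\vec D(\sigma_t(u),t)\le Z_t-u$. It remains to prove the downward bound
$$\vec D(t,\sigma_t(u))\le Z_t-u.\tag{5.1}$$
For $g=0$ this follows from Corollaries 3.6(ii) and 4.3 by letting $\theta\to0$. Suppose that $g\ge1$.

For almost every level $u$, no excursion interval of $Z$ above $u$ has a core time as an endpoint. Indeed, we can discard the countably many labels of nodes and of roots of trees. Such an endpoint would then end an excursion above $u$ of the label $B$ along the core. On a short arc of the core, the grafted trees have a law absolutely continuous with respect to a Poisson process. Those going below $u$ have intensity proportional to $(B_s-u)^{-2}ds$. This integral diverges at the ends of a Brownian excursion, a contradiction.

Fix $t$, and use the notation $J_t$ for $Z$ as well. For almost every $u\in(\min Z,Z_t)$, the endpoints of $J_t(u)$ are continuous at $u$ and are not core times. So there is $\kappa>0$ such that the closure of $J_t(u-4\kappa)\setminus J_t(u+4\kappa)$ contains no core time. For large $n$, every core time in $J=J_{nt}((u-2\kappa)R)$ then lies in $J_{nt}((u+3\kappa)R)$. There are two cases.

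- If $J$ contains no core time, it lies in the contour of one grafted tree. We apply Corollary 3.6(ii) to that tree.
- Otherwise, the trees meeting $J$ are consecutive and are rooted above $y_0=\lfloor(u+2\kappa)R\rfloor$. Below $y_0-1$, the geodesic $\gamma_{nt}$ is the geodesic of a junction of their forest at level $y_0$. We apply Proposition 3.5 to this forest. It is viewed as cyclic if $J$ contains all core times, and is otherwise extended by independent trees to a bi-infinite forest.

Given the core and the grafting points, there are polynomially many choices of trees, windows, junctions and integer levels. The conditioning on the total size has polynomial probability, apart from a negligible event. So these results hold for all choices at once, with probability tending to one.

The walks obtained are visible in $J$, so they are walks of $M_n$. Their cost $\vec L_\theta$ depends only on their own edges. Letting $\theta\to0$ in Corollary 4.3 gives
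$$\vec D(\sigma_t(a),\sigma_t(b))\le a-b\qquad\text{for }u-\kappa\le b\le a\le u+\kappa.$$
The function $u\mapsto\vec D(t,\sigma_t(u))$ is Lipschitz, since $\vec D\le CD^\circ$. We have shown that its derivative is at least $-1$ almost everywhere. This proves (5.1) and the claim.

It follows that $\max(\vec D(s,t),\vec D(t,s))$ is a pseudo-metric bounded by $D^\circ$ and vanishing on $\sim$. Hence $\vec D\le D$. Since $o$ is a uniform vertex, (2.1) shows that $\vec D(S,T)$ has the law of $Z_T-\min Z$ for independent uniform $S,T$. By Theorem 2.2(i) this is also the law of $D(S,T)$. So $\vec D=D$ almost everywhere, and everywhere by continuity. ∎

The contour spends unit time at each vertex. Proposition 5.2 therefore gives GHP convergence, and proves Theorem 1.3(i).

### 5.2. Transplanting a neighbourhood of the marked point

For the rest of this section $g\ge1$ and the cost is $L^M$ or $L^X_\theta$, so that $d$ is symmetric. Let $\rho_n$ be the least height of a core vertex minus $h_o$. By Proposition 2.3, $\rho_n/R\to\rho$.

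**Lemma 5.3.** *There is a constant $K_0$ such that*
$$\max\big\{|d(i,j)-c\,\delta(i,j)|:\ h_i,h_j\le h_o+\rho_n/(2K_0)\big\}=o_p(R).$$

*Proof.* Fix $\kappa>0$, and then $\varepsilon>0$ small in terms of $\kappa$. Shift the heights so that the lowest core vertex is at zero. Since $\rho>0$, it suffices to work on the event $\rho_n\ge3\kappa R$.

Call the cyclic forest at level $-\kappa R$ the *cap*. A rooted planar mobile also has caps, namely its forests $F_y$. We compare caps up to shifts of heights. The *depth* $\varrho$ of a cap is its level minus its least height. A pair of vertices is *bad* if both have height at most $h_o+\varrho/K_0$ and $|d(i,j)-c\,\delta(i,j)|>\varepsilon R$.

*Step 1: for $\varrho\ge\kappa R$, the existence of a bad pair depends only on the cap.* Suppose that two mobiles have the same cap, and that the first has no bad pair. Let $i,j$ have height at most $h_o+\varrho/K_0$. In the first mobile, (2.1) gives
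$$d(i,j)\le d(o,i)+d(o,j)\le2c(\varrho/K_0+1)+2\varepsilon R.$$
If $K_0$ is large and $\varepsilon$ is small, both $Kd(i,j)$ and $\delta(i,j)$ are at most $\varrho/4$.

In either mobile, a walk from $i$ with $|\omega|\le\varrho/3$ or $\mathrm{dur}(\omega)\le\varrho/3$ stays among the interior vertices of the cap. By the proof of Lemma 3.1(ii), these have the same incident edges in both maps. So $d(i,j)$ and $\delta(i,j)$ are the same in both.

Call a cap *faulty* if $\varrho\ge\kappa R$ and the mobiles with this cap have a bad pair. Fix $A$. Let $q_n$ be the supremum, over free forests at level $0$ with at most $AR^2$ trees, of the probability that the cap at level $-\kappa R$ is faulty.

*Step 2: $q_n\to0$.* Let $\mathcal T$ be a free tree planted at zero, and let $p_x$ be its number of trees at level $-x$. For $\beta>0$, Lemma 3.2 gives
$$\phi(2x)\le\mathbb P(p_x\ge\beta x^2)+C\beta\,\phi(x).$$
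For small $\beta$ this implies $\mathbb P(p_x\ge\beta x^2)\ge x^{-2}/C$. Take $x=R\sqrt{A/\beta}$. Since $\mathbb Ep_x=1$, there is $A'$ such that
$$\mathbb P(AR^2\le p_x\le A'R^2)\ge R^{-2}/C.$$

Consider a forest with $N\le AR^2$ trees that nearly attains $q_n$. On the event above, compare it with the first $N$ trees of $\mathcal T$ at level $-x$. By Lemma 3.3, their caps a further $\kappa R$ below can be coupled to agree with probability $1-o(1)$. Independently, with probability bounded below, none of the other trees has an edge that deep. So, with probability at least $(q_n-o(1))R^{-2}/C$, we have $p_x\ge AR^2$ and the planar map of $\mathcal T$ has a pair with $|d-c\,\delta|>\varepsilon R$.

We now bound this probability from above. By (2.3), sizes greater than $Bn$ contribute at most $CB^{-1/2}R^{-2}$. Given $p_x\ge AR^2$, a size less than $n/B$ has probability tending to zero as $B\to\infty$, and $\mathbb P(p_x\ge1)\le CR^{-2}$. The remaining sizes contribute $o(R^{-2})$, by Proposition 4.2. Letting $n\to\infty$ and then $B\to\infty$ gives $q_n\to0$.

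*Step 3: return to $U_n$.* Condition on the core and on the grafting points, whose number $N$ is of order $\sqrt n$. By (AC) and Lemma 3.2, the first $\beta N$ trees contribute to the cap with probability $O(\beta)$. The others have density at most $C\beta^{-2}$ with respect to free trees. For free trees, the forest at level $0$ has more than $AR^2$ trees with probability $O(1/A)$. So the cap of $U_n$ is faulty with probability at most
$$C\beta+C\beta^{-2}(1/A+q_n).$$
Let $n\to\infty$, then $A\to\infty$, then $\beta\to0$. Since $\varrho\ge\rho_n/2$, the lemma follows. ∎

### 5.3. From neighbourhoods to the whole surface

**Proposition 5.4.** *For every $g\ge0$, and for the costs $L^M$ and $L^X_\theta$,*
$$\max_{i,j}|d(i,j)-c\,\delta(i,j)|=o_p(R).$$

*Proof.* The case $g=0$ is Proposition 4.2. For $g\ge1$, choose independent uniform marked points $o_1,o_2,\dots$ in the same map. Each gives a mobile distributed as $U_n$, with its own value $\rho_n(o_a)$.

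Along a subsequence, the rescaled space, these points and the $\rho_n(o_a)/R$ converge jointly to $\mathbf S_g$, independent uniform points $x_a$, and numbers $\rho_a$. By Proposition 5.2, each pair $(\mathbf S_g,\rho_a)$ has the law of $(\mathbf S_g,\rho)$. So (2.5) gives $\inf_a\rho_a\ge\mathrm{sys}(\mathbf S_g)/2>0$. The $x_a$ are dense.

Consequently, for $\kappa$ small and with probability close to one, every pair with $\delta(i,j)\le\kappa R$ lies in the neighbourhood given by Lemma 5.3 around one of a bounded number of the $o_a$. For all these pairs, $d=c\,\delta+o_p(R)$.

Cut a path realising $\delta(i,j)$ into $O_p(1/\kappa)$ such pieces. This gives the upper bound. For the lower bound, a walk from $i$ to $j$ crosses each annulus $\{a\kappa R<\delta(i,\cdot)\le(a+1)\kappa R\}$ with $(a+1)\kappa R<\delta(i,j)$. Inside each annulus it has a subwalk whose ends are at $\delta$-distance in $[\kappa R-3,\kappa R]$. These subwalks are vertex-disjoint, and each costs at least $c\kappa R-o_p(R)$. Apply (C3) and let $\kappa\to0$. ∎

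For the cost $L^M$ this is the first half of Theorem 1.3(ii), and it implies Corollary 1.4.

## 6. The associated Riemann surface

It remains to remove the penalty $\theta|\omega|$ from $L^X_\theta$. We use a path-counting argument in the style of Kesten [15]. Its input is a Poisson-type bound on the subgraphs of $M_n$.

**Lemma 6.1.** *Let $\Gamma$ be a connected loopless multigraph with $k\ge1$ numbered edges, and let $A\subset(\mathbb S^2)^k$ be measurable. The expected number of embeddings of $\Gamma$ in $M_n$ whose critical values lie in $A$ is at most $n^CC^k\nu^{\otimes k}(A)$, where $C$ depends only on $g$.*

*Proof.* Consider a permutation of $m$ points with cycle lengths $\mu_1,\dots,\mu_l$. By the ELSV formula [12], its number of transitive factorisations into $r=m+l-2+2g'$ transpositions is
$$r!\prod_i\frac{\mu_i^{\mu_i+1}}{\mu_i!}\int_{\overline{\mathcal M}_{g',l}}\frac{1-\lambda_1+\dots\pm\lambda_{g'}}{\prod_i(1-\mu_i\psi_i)}.\tag{6.1}$$
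For $g'=0$ the integral equals $m^{l-3}$, and this is its conventional value for $l\le2$.

In general, $|\int\lambda_j\prod\psi_i^{a_i}|$ is at most $C_{g'}$ times the multinomial coefficient $(\sum a_i)!/\prod a_i!$. This follows by induction on $l$. The string equation is Pascal's rule for these coefficients. The dilaton equation has the factor $2g'-3+l\le\sum a_i$. Only finitely many integrals are reducible by neither equation. Hence the integral in (6.1) is at most $C_{g'}m^{3g'-3+l}$.

Let $\Gamma$ have $v$ vertices. There are $n!/(n-v)!$ choices for their images, and $\ell!/(\ell-k)!$ choices of critical values for the edges. We must bound the probability that $k$ specified factors of (1.1) take specified values. The braid move $(\tau,\tau')\mapsto(\tau',\tau'\tau\tau')$ preserves the uniform law, and moves $\tau'$ to the left without changing it. So we may assume that the specified factors are the first $k$.

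Their product has some number $f$ of cycles on the $v$ chosen points, and $k\ge v+f-2$. Consider the orbits of the remaining factors. Orbit $a$ has $n_a$ points and genus $g_a$. It contains $f_a\ge1$ of these cycles, of total length $m_a$. The Riemann–Hurwitz formula gives
$$\sum_a(g_a+f_a-1)\le g.$$
So there are at most $n^C$ ways to group the cycles and choose the genera. For each, (6.1) bounds the number of completions by
$$n^{3g}(n-v)!\,(\ell-k)!\sum_{\sum n_a=n}\ \prod_a\frac{C^{m_a}\,n_a^{\,n_a-m_a-2}}{(n_a-m_a)!}\le n^{3g}(n-v)!\,(\ell-k)!\,C^ve^n.$$
Here we used $n_a^j/j!\le e^{n_a}$ and $\sum j^{-2}<\infty$. The expected number of embeddings is thus at most $n^CC^k\,n!\,e^n\,\ell!\,\nu^{\otimes k}(A)/N_{g,n}$. We conclude by (2.2) and Stirling's formula. ∎

**Proposition 6.2.** *With probability tending to one, any two vertices $i,j$ are joined by a walk $\omega$ with*
$$\mathrm{len}(\omega)\le d_X(i,j)+1\qquad\text{and}\qquad|\omega|\le C\big(d_X(i,j)+\log n\big).$$

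*Proof.* A connected subgraph of $M_n$ with $k$ edges, with the cyclic orders given by the times, is a map of genus at most $g$. There are at most $C^k$ such maps. A *corner* of the subgraph is an arc of a circle between two consecutive edges of the subgraph. Its *span* is the least total length of a set of corners which connects all its edges to each other.

A minimal such set has $k-1$ corners, and there are at most $4^k$ choices. Under $\nu^{\otimes k}$ the corresponding time differences are independent and uniform. Their sum is at most $\alpha k$ with probability at most $(\alpha k)^{k-1}/(k-1)!\le e^k\alpha^{k-1}$.

Call an edge *polar* if its critical value is within distance $\beta$ of a pole. The probability of this tends to zero with $\beta$. Choose $\alpha$ small and then $\beta$ small. By Lemma 6.1 and a union bound, with probability tending to one, every connected subgraph with $k\ge C\log n$ edges satisfies
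$$\text{span}\ge\alpha k,\qquad\#\{\text{polar edges}\}\le\alpha k/2.\tag{6.2}$$

A shortest path from $i$ to $j$ in $X_n$ is a concatenation of great-circle arcs, joined at distinct ramification points. Along an arc of length $s$, the longitude varies by at most $1/2+Cs$, counting a passage through a pole as a half turn. If both ends of the arc are at distance at least $\beta$ from the poles, it varies by at most $Cs/\beta$. So the total variation is at most
$$C\,d_X(i,j)/\beta+q+2,$$
where $q$ is the number of polar ramification points on the path.

Perturb the path so that it avoids the ramification points, avoids the poles except at its ends, and crosses slits transversally. We let it pass through the longitude of each ramification point that it used to meet. This can be done while adding at most one to its length and to the bound on its variation. Let $\omega$ be the resulting walk. Let $\Gamma$ consist of the edges of $\omega$ and those whose ramification point lies on the original path, and let $k$ be their number.

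The graph $\Gamma$ is connected, and the corners swept by the longitude of the path connect all its edges. So its span is at most the total variation. By (6.2), either $k\le C\log n$ or
$$\alpha k\le C\,d_X(i,j)/\beta+\alpha k/2+3.$$
Since $|\omega|\le k$, the proposition follows. ∎

*Proof of Theorems 1.2 and 1.3(ii).* Let $d_\theta$ and $c_\theta$ be the distance and the time constant of $L^X_\theta$. By Proposition 6.2, with probability tending to one,
$$d_X\le d_\theta\le d_X+1+C\theta(d_X+\log n)\qquad\text{on }[n]^2.$$
The constants $c_\theta$ decrease to a limit $c_\nu$ as $\theta\to0$. They were defined on forests, so they do not depend on $g$. Applying Proposition 5.4 and letting $\theta\to0$ gives
$$\max_{i,j}|d_X(i,j)-c_\nu\delta(i,j)|=o_p(R).$$
Proposition 6.2 also gives $\delta\le d_M\le C(d_X+\log n)$, so $c_\nu>0$. This completes the proof of Theorem 1.3.

Finally, every sheet has area $4\pi$ and lies within distance $\pi$ of its south pole. So the GHP distance between the rescaled surface $X_n$ and the rescaled space $([n],d_X)$ tends to zero. Theorem 1.2 follows from Theorem 1.3(i). ∎
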